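\documentclass[11pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[skip=5pt,indent=0pt]{parskip}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\sa}{\mathfrak s}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\dist}{dist}

\title{The Center of Gravity Method Is Not Optimal:\\ Long-Run Rates of Cutting-Plane Methods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A cut through the centroid of a convex body retains at most $1-1/e$ of its volume. A cut through its John center retains at most $\sqrt e/2$ of its largest inscribed-ellipsoid volume. We show that, in high dimension, each bound can be nearly attained at every step of an infinite run. This determines the worst-case rates of the center of gravity method and of the method of inscribed ellipsoids. We then prove that neither method is optimal. For a monotone, affinely covariant size functional $\Phi$ and an $L^p$-Santal\'o point $\sa(K)$, every halfspace $H$ through $\sa(K)$ satisfies
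\[
\Phi(K\cap H)\le0.63\,\Phi(K),\qquad 0.63<1-1/e,
\]
in every dimension. The oracle complexity of convex feasibility is $(c_*+o(1))\,n\log(1/\eps)$, with the same constant $1/\log2<c_*<2.165$ for deterministic and randomized algorithms. Deterministic first-order convex minimization needs at least $(1-o(1))\,n\log_2(1/\eps)$ queries at high accuracy.
\end{abstract}

\section{Introduction}

For a convex body $K\subset\R^n$, write $|K|$ for its volume and $w(K)$ for the volume of its John ellipsoid, the largest ellipsoid it contains. A cutting-plane method queries an oracle at a center of $K$ and retains a closed halfspace $H$ whose boundary contains that center. The two classical centers satisfy
\begin{equation}\label{eq:classical}
|K\cap H|\le\Bigl(1-\frac1e\Bigr)|K|\quad\text{(centroid)},\qquad
w(K\cap H)\le\frac{\sqrt e}2\,w(K)\quad\text{(John center)}.
\end{equation}
The first inequality is Gr\"unbaum's \cite{Gr}. The second is due to Zhou, Zou and Liu \cite{ZZL}, and Zhou \cite{Zh} found its sharp form in each dimension.

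A factor $\rho$ per cut gives relative accuracy $\eps$ after $n\log(1/\eps)/\log(1/\rho)$ queries, where $\log$ is the natural logarithm. For the centroid this is about $2.18\,n\log(1/\eps)$. To our knowledge, no smaller dimension-independent coefficient has been found since the method appeared in 1965 \cite{Le,Ne}.

Sharpness for one cut does not determine the speed of a method, because the extremal bodies in \eqref{eq:classical} are cones and the cut destroys them. We therefore ask how fast these methods are over many cuts, and whether any method is faster.

\subsection{Main results}

\paragraph{A faster center.} Put $q=40$ and define
\begin{equation}\label{eq:phi}
Z_K(\xi)=\int_Ke^{\xi\cdot z}\,dz,\qquad
\phi_K(x)=\log\int_{\R^n}\Bigl(\frac{e^{\xi\cdot x}}{Z_K(\xi)}\Bigr)^qd\xi .
\end{equation}
The unique minimizer $\sa(K)$ of $\phi_K$ is the $L^{1/q}$-Santal\'o point of \cite{BMR}. Set
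\[
\Phi(K)=\exp\Bigl(-\frac{\phi_K(\sa(K))}{q+1}\Bigr).
\]
Like volume, $\Phi$ increases under inclusion, and an affine map multiplies it by the absolute value of its determinant.

\begin{theorem}[contraction below Gr\"unbaum's constant]\label{thm:main}
Let $K\subset\R^n$, $n\ge1$, be a convex body and $H$ a closed halfspace with $\sa(K)\in\partial H$. Then
\[
\Phi(K\cap H)\le0.63\,\Phi(K).
\]
\end{theorem}

\begin{corollary}[query bounds]\label{cor:main}
Start from a convex body $K_0$, and always query and cut through $\sa(K_t)$.
\begin{enumerate}
\item[(i)] A convex set in $K_0$ that contains a translate of $\eps K_0$ is hit after at most $n\log(1/\eps)/\log(1/0.63)\le2.165\,n\log(1/\eps)$ unsuccessful separation queries.
\item[(ii)] For a convex function $f$, the best of the first $T$ subgradient queries has error at most $0.63^{T/n}(\max_{K_0}f-\min_{K_0}f)$.
\end{enumerate}
\end{corollary}

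The gain over $1-1/e=0.6321\ldots$ is small. It is nevertheless a gain over the actual behavior of the center of gravity method, as the next theorem shows.

\paragraph{Successive cuts.} Zhou \cite{Zh} asks whether consecutive John cuts obey a better bound than the product of the one-step bounds. No dimension-independent improvement of the rate exists, for either classical center.

\begin{theorem}[long-run sharpness]\label{thm:long}
Consider the centroid with $\rho_0=1-1/e$, or the John center with $\rho_0=\sqrt e/2$. Let $\delta>0$ and let $n$ be sufficiently large. There are $\rho\in[\rho_0-\delta,\rho_0]$, a coordinate permutation $\Pi$, and convex bodies $K_{t+1}=K_t\cap H_t$ in $\R^n$, with $\partial H_t$ through the center of $K_t$, such that
\[
K_t=\rho^{t/n}\,\Pi^tK_0\qquad\text{for all }t\ge0.
\]
In particular, $|K_t|=\rho^t|K_0|$ and $w(K_t)=\rho^tw(K_0)$.
\end{theorem}

\paragraph{The optimal constant.} Let $N(n,\eps)$ and $N^{\rm r}(n,\eps)$ be the deterministic and randomized query complexities of convex feasibility. Let $N^{\min}(n,\eps)$ be the deterministic first-order complexity of Lipschitz convex minimization on the unit ball. Section~\ref{sec:models} gives the definitions.

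\begin{theorem}[feasibility]\label{thm:feas}
There is a constant $c_*$ with $1/\log2<c_*<2.165$ such that
\[
N^{\rm r}(n,\eps)\le N(n,\eps)\le c_*\,n\log(1/\eps)\qquad(n\ge1,\ 0<\eps<1).
\]
Both complexities equal $(c_*-o(1))\,n\log(1/\eps)$ as $n\to\infty$ and $\eps\to0$, at any relative rate.
\end{theorem}

\begin{theorem}[minimization]\label{thm:min}
For every $\delta>0$ there is $C$ such that, for $n\ge C$ and $\eps\le n^{-C}$,
\[
(1-\delta)\,n\log_2(1/\eps)\le N^{\min}(n,\eps)\le\lceil2.165\,n\log(2/\eps)\rceil .
\]
\end{theorem}

We do not determine $c_*$. We count oracle calls only, and make no claim about the cost of computing $\sa(K)$.

\paragraph{Organization.} Section~\ref{sec:prelim} collects the background. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main} by reduction to one variable. Section~\ref{sec:long} constructs the self-similar runs, and Section~\ref{sec:lower} treats arbitrary algorithms. Table~\ref{tab} compares the resulting constants.

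\begin{table}[ht]
\centering\small
\begin{tabular}{@{}lll@{}}
\toprule
Method & Coefficient of $n\log(1/\eps)$ & Location\\
\midrule
Inscribed ellipsoids & exactly $1/(\log2-\frac12)=5.177\ldots$ & Theorem~\ref{thm:long}\\
Center of gravity & exactly $1/\log\frac e{e-1}=2.180\ldots$ & Theorem~\ref{thm:long}\\
$L^p$-Santal\'o point & at most $2.165$ & Theorem~\ref{thm:main}\\
Best for feasibility & $c_*$, with $1.442\ldots<c_*<2.165$ & Theorem~\ref{thm:feas}\\
Best for minimization & between $1.442\ldots$ and $2.165$ & Theorem~\ref{thm:min}\\
\bottomrule
\end{tabular}
\caption{Worst-case leading constants in high dimension and at high accuracy.}\label{tab}
\end{table}

\subsection{Related work}

Levin \cite{Le} and Newman \cite{Ne} introduced the center of gravity method. Nemirovski and Yudin \cite{NY} proved it optimal up to a constant factor; see \cite{BGP} for randomized lower bounds of the same order. Later methods attain this order with cheaper centers \cite{TKE,Va,BV}. The method of inscribed ellipsoids is from \cite{TKE}. Khachiyan \cite{Kh} conjectured the constant $\sqrt e/2$, and \cite{ZZL,Zh} settle the problem for a single cut.

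For feasibility, bisecting coordinates gives the classical lower bound $n\lfloor\log_2(1/\eps)\rfloor$. For minimization, the classical adversary flattens the function after each round of bisections and thereby loses a constant factor. Basu and Oertel \cite{BO} show that a subgradient oracle can preserve about half of the volume at each step, which does not by itself bound the objective error. Our proof of Theorem~\ref{thm:min} uses a distance penalty in the spirit of the wall function of \cite{BJ}.

The function $e^{\phi_K}$ is a normalized $L^p$-Mahler volume, introduced by Berndtsson, Mastrantonis and Rubinstein \cite{BMR}. For $q=1$ it is essentially the Bergman kernel of a tube domain. We know of no earlier study of its behavior under cuts. The comparisons by sign changes in Section~\ref{sec:main} are a standard technique for log-concave functions \cite{KPB}.

\section{Preliminaries}\label{sec:prelim}

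\subsection{Oracle models}\label{sec:models}

Let $Q^n=[-1,1]^n$. In the \emph{feasibility problem}, an unknown compact convex set $P\subseteq Q^n$ contains a translate of $\eps Q^n$. A query in $P$ ends the search. Any other query is answered by a closed halfspace that contains $P$ and misses the query.

Let $N(n,\eps)$ be the least worst-case number of unsuccessful queries of a deterministic algorithm. By backward induction, $N(n,\eps)\ge T$ exactly when an adversary can answer any $T$ adaptive queries while leaving a translate of $\eps Q^n$ uncut in $Q^n$.

Let $N^{\rm r}(n,\eps)$ be the least $T$ for which some randomized algorithm has at most $T$ unsuccessful queries with probability at least $1/2$. This must hold for every $P$ fixed in advance and every rule for choosing valid answers. The rule may depend on earlier queries.

In the \emph{minimization problem}, $f:\R^n\to\R$ is convex and $1$-Lipschitz, and a query returns a value and a subgradient. Let $N^{\min}(n,\eps)$ be the least worst-case number of queries with which a deterministic algorithm finds an $\eps$-minimizer of $f$ on the Euclidean unit ball $B_2^n$.

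\subsection{The potential}

\begin{lemma}[basic properties; cf.\ \cite{BMR}]\label{lem:basic}
The function $\phi_K$ has a unique minimizer, which lies in $\inte K$. If $\sa(K)=0$, then $\int\xi\,Z_K(\xi)^{-q}d\xi=0$. The functional $\Phi$ is monotone under inclusion, and $\Phi(AK+a)=|\det A|\,\Phi(K)$ for invertible $A$.
\end{lemma}

\begin{proof}
For $x\in\inte K$ the integrand in \eqref{eq:phi} decays exponentially. For any other $x$ it is nondecreasing along a separating direction, so $\phi_K(x)=\infty$. By Fatou's lemma and H\"older's inequality, $\phi_K$ is lower semicontinuous and strictly convex on its domain. Hence it has a unique minimizer, at which its gradient vanishes. Enlarging $K$ increases $Z_K$, and a change of variables gives $\phi_{AK+a}(Ax+a)=\phi_K(x)-(q+1)\log|\det A|$.
\end{proof}

\subsection{Log-concave variables}

Marginals and convolutions of log-concave functions are log-concave, by Pr\'ekopa's theorem. We need two further facts.

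\begin{lemma}[moment bounds]\label{lem:moments}
Let $W$ be a real log-concave random variable with variance $\sigma^2>0$. Then
\[
|\E(W-\E W)^3|\le2\sigma^3,\qquad
\E e^{uW}\,\E e^{-uW}\le\frac1{1-\sigma^2u^2}\quad(|u|<1/\sigma).
\]
\end{lemma}

\begin{proof}
The first bound is \cite[Lemma 2]{BE}. For the second, let $W'$ be an independent copy and put $R=|W-W'|$. This variable has a log-concave density on $[0,\infty)$, so the sequence $\E R^j/j!$, $j\ge0$, is log-concave \cite{KPB}. Thus $\E R^{2j}/(2j)!\le(\E R^2/2)^j=\sigma^{2j}$. Now sum the series for $\E\cosh(uR)$.
\end{proof}

\section{Proof of the contraction bound}\label{sec:main}

Gr\"unbaum's bound is tight for an exponential marginal truncated at its mean. That truncation keeps $63\%$ of the mass but only $28\%$ of the standard deviation. The integral in \eqref{eq:phi} responds to both changes. The following estimate shows that the combined effect is always large enough.

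\begin{proposition}[one-dimensional estimate]\label{prop:1d}
Let $f$ be a log-concave function on $\R$ with compact support containing $0$ in its interior. Put
\[
Z(u)=\int_\R e^{uz}f(z)\,dz,\quad A(u)=\int_0^\infty e^{uz}f(z)\,dz,\quad
I=\int_\R Z^{-q}du,\quad \bar u=\frac1I\int_\R uZ^{-q}du .
\]
Then, for every $y\in\R$,
\begin{equation}\label{eq:1d}
\int_\R e^{y(u-\bar u)}A(u)^{-q}\,du\ge0.63^{-(q+1)}I .
\end{equation}
\end{proposition}

\subsection{Proof of the one-dimensional estimate}

Since $A(u)\to0$ as $u\to-\infty$, the left side is infinite for $y\le0$. Assume $y>0$.

\textbf{Step 1: make the discarded side exponential.}
Let $f_\tau=f$ on $[0,\infty)$ and $f_\tau(z)=f(0)e^{\tau z}$ for $z<0$. Define $Z_\tau,I_\tau,\bar u_\tau$ accordingly, with $Z_\tau=\infty$ on $(-\infty,-\tau]$. Let $\tau_0$ be the left derivative of $\log f$ at $0$. Then $f_\tau$ is log-concave for $\tau\ge\tau_0$, and $f_{\tau_0}\ge f$. The quantity $I_\tau$ is continuous in $\tau$, is at most $I$ at $\tau_0$, and tends to infinity. Choose $\tau\ge\tau_0$ with $I_\tau=I$.

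By log-concavity, there is $z_0\le0$ with $f\le f_\tau$ to the left of $z_0$ and $f\ge f_\tau$ to the right. Hence
\[
e^{-uz_0}\bigl(Z(u)-Z_\tau(u)\bigr)=\int e^{u(z-z_0)}(f-f_\tau)\,dz
\]
is nondecreasing in $u$. So $Z^{-q}-Z_\tau^{-q}$ has integral zero and changes sign once, from positive to negative. It follows that $\bar u\le\bar u_\tau$. As $A$ is unchanged and $y>0$, it suffices to prove \eqref{eq:1d} for $f_\tau$.

The assertion is invariant under multiplying $f$ by $Ce^{az}$ and under positive rescaling of $z$. Since $\bar u_\tau>-\tau$, we may therefore assume that $f$ is a log-concave probability density with
\[
f(z)=be^z\quad(z\le0),\qquad \bar u=0 .
\]
Write $b=e^{-\ell}$ and $p=1-b$ for the discarded and retained masses. Let $m$ and $\sigma^2$ be the mean and variance of $f$. The probability density $\pi=Z^{-q}/I$ on $(-1,\infty)$ has mean zero, and $\pi(0)=1/I$.

\textbf{Step 2: bound $I$.}
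The function $F(z)=e^{-z}f(z)$ is nonincreasing. Integration by parts gives $(1+u)Z(u)=\int e^{(1+u)z}\,(-dF)$, which is log-convex in $u$. Hence $\pi/\gamma$ is log-concave, where $\gamma$ is the probability density
\[
\gamma(u)=\frac{(q+1)^{q+1}}{q!}(1+u)^qe^{-(q+1)(1+u)} .
\]
Nonnegativity of relative entropy and Jensen's inequality give $0\le\E_\pi\log(\pi/\gamma)\le\log(\pi(0)/\gamma(0))$. By Stirling's bound,
\begin{equation}\label{eq:I}
I\le\frac{q!\,e^{q+1}}{(q+1)^{q+1}}\le\sqrt{\frac{2\pi}{41}}\;e^{1/492}.
\end{equation}

\textbf{Step 3: bound the mean.}
Put $\Lambda=\log Z$. Lemma~\ref{lem:moments}, applied to the exponential tilts of $f$, shows that $(\Lambda'')^{-1/2}$ is $1$-Lipschitz. Thus $\Lambda''(u)\ge(1/\sigma+u)^{-2}$ for $u\ge0$, and the reverse inequality holds for $-1/\sigma<u\le0$. Integrating from $0$ gives
\[
(1+\sigma u)\Lambda'(u)\ge(m+\sigma)(1+\sigma u)-\sigma .
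\]
This also holds for $u\le-1/\sigma$, where $\Lambda'(u)\le m$. Now integrate against $\pi$. The right side has mean $m$. Since $\pi'=-q\Lambda'\pi$, the left side has mean $\sigma/q$. Therefore
\begin{equation}\label{eq:mean}
m\le\sigma/q .
\end{equation}

\textbf{Step 4: compare with a two-sided exponential.}
For $0\le\eta\le e^\ell-1$, put $L=\ell-\log(1+\eta)\ge0$ and
\[
f^\eta(z)=be^z\quad(z\le L),\qquad f^\eta(z)=be^{L-(z-L)/\eta}\quad(z>L),
\]
where the second expression is zero if $\eta=0$. This is a probability density with mean $L+\eta-1$ and variance $1+\eta^2$.

We have $f\le be^z$ everywhere. At $\eta=0$, the difference $f-f^\eta$ is first nonpositive and then nonnegative, so $f^\eta$ has mean at most $m$. At $L=0$ the signs are reversed, so its mean is at least $m$. Choose $\eta$ for which the means agree.

By log-concavity, the set $\{f>f^\eta\}$ is empty or an interval with endpoints $z_1,z_2$. In the latter case $\int(z-z_1)(z-z_2)(f-f^\eta)\le0$. In both cases
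\begin{equation}\label{eq:match}
m+1=\ell+\eta-\log(1+\eta),\qquad\sigma^2\le1+\eta^2 .
\end{equation}
Put $\ell_0=1+1/q$ and $h=\eta^2/(2+2\eta)$. Then $\eta-\log(1+\eta)\ge h$ and $\sqrt{1+\eta^2}-1\le2h$. So \eqref{eq:mean} and \eqref{eq:match} yield
\begin{equation}\label{eq:ell}
\ell_0-\ell\ge(1-2/q)\,h\ge0 .
\end{equation}

\textbf{Step 5: use the variance of the retained side.}
Let $W$ have density $f/p$ on $[0,\infty)$, with variance $\sigma_+^2$. The discarded side has mean $-1$ and variance $1$, so $m+1=p(\E W+1)$. The law of total variance gives
\[
\sigma_+^2=1+\frac{\sigma^2-1}p-\frac{b(m+1)^2}{p^2}\le V(\ell)+\frac{\eta^2}p,\qquad
V(\ell)=1-\Bigl(\frac{\ell}{2\sinh(\ell/2)}\Bigr)^2 .
\]
Here we used $m+1\ge\ell$ and $b/p^2=1/(4\sinh^2(\ell/2))$. The function $V$ is increasing. With $p_0=1-e^{-\ell_0}\ge p$ and $V_0=V(\ell_0)$, we obtain
\begin{equation}\label{eq:var}
\sigma_+^2\le\frac{p_0}p\,V_0\Bigl(1+\frac{\eta^2}{p_0V_0}\Bigr).
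\end{equation}

Next, $A(u)=p\,\E e^{uW}$. Pair $u$ with $-u$, and apply AM--GM and Lemma~\ref{lem:moments}:
\begin{equation}\label{eq:pair}
\int e^{yu}A^{-q}du\ge\int\bigl(A(u)A(-u)\bigr)^{-q/2}du
\ge\frac{p^{-q}}{\sigma_+}\int_{-1}^1(1-r^2)^{20}dr
\ge\frac{p^{-q}}{\sigma_+}\sqrt{\frac{2\pi}{42}} .
\end{equation}
The last integral equals $\sqrt\pi\,\Gamma(21)/\Gamma(21.5)$, and $\Gamma(21.5)\le\sqrt{21}\,\Gamma(21)$.

\textbf{Step 6: collect the constants.}
For $\ell_0=1.025$,
\[
0.6412<p_0<0.64121,\qquad0.0831<V_0<0.0832,\qquad e^{\ell_0}-1<1.79 .
\]
In particular $1/(p_0V_0)<19$. By \eqref{eq:var},
\[
\log\frac{p^{-q}}{\sigma_+}\ge-40\log p_0-\tfrac12\log V_0
+\Bigl[39.5\log\frac{p_0}p-\tfrac12\log(1+19\eta^2)\Bigr].
\]
The bracket is nonnegative. Indeed, convexity of $-\log(1-e^{-\ell})$ and \eqref{eq:ell} give
\[
39.5\log\frac{p_0}p\ge\frac{39.5\cdot0.95}{1.79}\,h\ge20h .
\]
On the other hand, $\log(1+x)\le x/\sqrt{1+x}$ and $(1+\eta)^2\le\frac{20}{19}(1+19\eta^2)$ give
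\[
\tfrac12\log(1+19\eta^2)\le\sqrt{380}\,h\le20h .
\]
Hence $\log(p^{-q}/\sigma_+)>17.77+1.24$. By \eqref{eq:I} and \eqref{eq:pair},
\[
\log\frac{\int e^{yu}A^{-q}du}{I}>19.01-\frac12\log\frac{42}{41}-\frac1{492}>18.99>41\log\frac1{0.63}=18.943\ldots
\]
This proves Proposition~\ref{prop:1d}.\qed

\subsection{Completion of the geometric bound}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose coordinates with $\sa(K)=0$ and $H=\{z_1\ge0\}$, and write $\xi=(u,\xi')$. For fixed $\xi'$, the function
\[
f_{\xi'}(z_1)=\int e^{\xi'\cdot z'}\,\mathbf 1_K(z_1,z')\,dz'
\]
satisfies the hypotheses of Proposition~\ref{prop:1d}. Its transforms are $Z=Z_K(\cdot,\xi')$ and $A=Z_{K\cap H}(\cdot,\xi')$. Denote the corresponding quantities by $I(\xi')$ and $\bar u(\xi')$. For any $x=(x_1,x')$, apply \eqref{eq:1d} with $y=qx_1$ on each line:
\[
e^{\phi_{K\cap H}(x)}\ge0.63^{-(q+1)}\int e^{q(x_1\bar u(\xi')+x'\cdot\xi')}\,I(\xi')\,d\xi' .
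\]
The measure $I(\xi')d\xi'$ has mass $e^{\phi_K(0)}$. By Lemma~\ref{lem:basic}, both $\bar u(\xi')$ and $\xi'$ have mean zero under it. Jensen's inequality now gives
\[
\phi_{K\cap H}(x)\ge\phi_K(0)+(q+1)\log(1/0.63)
\]
for every $x$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
If $K_T$ contains a translate of $\eps K_0$, then $\eps^n\Phi(K_0)\le\Phi(K_T)\le0.63^T\Phi(K_0)$. This proves (i).

For (ii), we may assume that no returned subgradient vanishes. Let $x^*$ minimize $f$ on $K_0$, and take $0.63^{T/n}<\eps\le1$. Some point $y\in x^*+\eps(K_0-x^*)$ has been removed, say by the cut at $x_t$. Then $f(x_t)<f(y)\le f(x^*)+\eps(\max_{K_0}f-f(x^*))$.
\end{proof}

\section{Successive cuts}\label{sec:long}

To sustain the extremal factor, a run must rebuild the cone directions that it truncates. We truncate one coordinate at a time and couple every cut to a common scale variable. Later cuts lower that variable, which releases the earlier truncations.

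\subsection{A self-similar cut}

Fix an integer $\alpha\ge2$, and put $k=\alpha^2$ and $m=n-k-1$. For $\tau\ge0$, let $K(\tau)$ consist of the points $(x,s,y)\in\R^k\times\R\times\R^m$ with
\[
x\ge0,\qquad\|y\|+\sum_ix_i\le s,\qquad s+\alpha x_i\le me^{\tau i/m}\quad(1\le i\le k).
\]
Let $H=\{s+\alpha x_k\le m\}$. This cut replaces the largest right-hand side by the one with index $0$. Therefore
\begin{equation}\label{eq:self}
K(\tau)\cap H=e^{-\tau/m}\,\Pi K(\tau)
\end{equation}
for a cyclic permutation $\Pi$ of the $x$-coordinates. Let $D(\tau)$ be the value of $s+\alpha x_k-m$ at the chosen center of $K(\tau)$. The cut is central exactly when $D(\tau)=0$.

\begin{proposition}[position of the center]\label{prop:D}
Fix $\tau>\log(1/\rho_0)$. If $\alpha$ is large, and $m$ is large in terms of $\alpha$, then $D(\tau)>0$.
\end{proposition}

The proof occupies Sections~\ref{sec:limit}--\ref{sec:john}.

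\subsection{The limiting polyhedron}\label{sec:limit}

Put $u=s-m$ and $h=u-\sum_ix_i$. The linear constraints define
\[
P_m=\{(x,u):x\ge0,\ u+\alpha x_i\le m(e^{\tau i/m}-1)\}.
\]
These sets decrease to $P=\{x\ge0,\ u+\alpha x_i\le\tau i\}$. For large $m$ they lie in $P+e_u$, where $e_u$ is the unit vector of the $u$-axis.

Write $r=-u/\alpha$ and $r_i=r+\tau i/\alpha$, so that $P$ is given by $0\le x_i\le r_i$. For $r>0$, define
\[
\psi(r)=\log(1-e^{-r})\quad\text{(centroid)},\qquad
\psi(r)=\max_{0<a\le r/2}(1+\log a-a)\quad\text{(John center)},
\]
and put $\psi=-\infty$ elsewhere. In both cases $\psi$ is concave, is strictly increasing while negative, and satisfies $\psi(1)=\log\rho_0$.

As $\alpha\to\infty$, the concave functions
\[
\Psi_\alpha(r)=-r+\frac1\alpha\sum_{i=1}^k\psi(r_i)
\]
converge locally uniformly on $(0,\infty)$ to $-r+\tau^{-1}\int_r^\infty\psi$. The limit has a unique maximizer $r_*$, determined by $\psi(r_*)=-\tau$. Our assumption on $\tau$ means that
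\begin{equation}\label{eq:rstar}
r_*<1 .
\end{equation}
By concavity, for each small $\theta>0$ there is $c>0$ such that, for all large $\alpha$,
\begin{equation}\label{eq:peak}
\Psi_\alpha(r)\le\Psi_\alpha(r_*)-c|r-r_*|\qquad\text{whenever }|r-r_*|\ge\theta .
\end{equation}

\subsection{The centroid}

For a uniform point of $K(\tau)$, the density of $(x,u)$ is proportional to $(1+h/m)_+^m\le e^h$ on $P_m$. By dominated convergence, as $m\to\infty$ its mean tends to the mean of the density proportional to $e^h$ on $P$.

Under this limiting law, $r$ has density proportional to $e^{\alpha\Psi_\alpha(r)}$. By \eqref{eq:peak} and locally uniform convergence, $\E r\to r_*$ as $\alpha\to\infty$. Given $r$, the variable $x_k$ is a standard exponential truncated at $r_k\ge\tau\alpha-\tau/\alpha$, so $\E x_k\to1$. Thus
\[
\E(u+\alpha x_k)=\alpha(1-r_*+o(1)),
\]
which is positive for large $\alpha$ by \eqref{eq:rstar}. This proves Proposition~\ref{prop:D} for the centroid.

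\subsection{The John center}\label{sec:john}

\textbf{Pass to the limit in $m$.}
By uniqueness, the John ellipsoid of $K(\tau)$ is invariant under orthogonal maps of $y$. Its shape matrix therefore has the form $A\oplus\varrho I_m$, and its projection to the $(x,u)$-space is an ellipsoid $\mathcal E=(z,u)+AB_2^{k+1}\subseteq P_m$. Let $v_1,\dots,v_k,v_0$ be the rows of $A$ for the coordinates $x_1,\dots,x_k,u$. In this subsection, $h$, $r$ and $r_i$ are evaluated at the center $(z,u)$.

The cone constraint reads $\sqrt{\varrho^2+\|v_0-\sum_{i\ge1}v_i\|^2}\le m+h$. Eliminating $\varrho$, we see that $\mathcal E$ maximizes
\[
\mathcal J_m=\log|\det A|+\frac m2\log\Bigl[\Bigl(1+\frac hm\Bigr)^2-\frac{\|v_0-\sum_{i\ge1}v_i\|^2}{m^2}\Bigr]
\]
over ellipsoids in $P_m$ for which some $\varrho>0$ is feasible. We have $\mathcal J_m\le\mathcal J:=\log|\det A|+h$, and $\mathcal J_m\to\mathcal J$ pointwise.

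The functional $u-\sum_ix_i$ is bounded above on $P+e_u$. Hence an ellipsoid in $P+e_u$ lies in a ball of radius $O(1+|h|)$ about the origin, and $\mathcal J$ has compact superlevel sets. It follows that the maximizers of $\mathcal J_m$ stay in a compact set, and that every limit point maximizes $\mathcal J$ over ellipsoids in $P$. It remains to show that every such maximizer has $u+\alpha z_k>0$ when $\alpha$ is large.

\textbf{Locate $u$.}
Containment in $P$ means
\[
\|v_i\|\le z_i,\qquad z_i+\|v_i+v_0/\alpha\|\le r_i\qquad(1\le i\le k).
\]
In particular $\|v_0\|\le\alpha r_1$. Let $a_i$ be the distance from $v_i$ to $\R v_0$. Then $a_i\le z_i$ and $2a_i\le r_i$. Hadamard's inequality gives $|\det A|\le\|v_0\|\prod_ia_i$, so
\[
\mathcal J+k\le\log(\alpha r_1)+\alpha\Psi_\alpha(r).
\]
For a competitor, take orthogonal rows with
\[
\|v_0\|=1,\qquad \|v_i\|=z_i=\min\{1,(r_*+\tau i/\alpha)/2\},\qquad u=-\alpha r_*-1 .
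\]
It is feasible and has $\mathcal J+k=\alpha\Psi_\alpha(r_*)-1$. By \eqref{eq:peak}, every maximizer satisfies $r=r_*+o(1)$ as $\alpha\to\infty$.

\textbf{Locate $z_k$.}
In a maximizer, replace $z_k$ by $1$ and $v_k$ by a unit vector orthogonal to the other rows. The result is feasible for large $\alpha$, because $2+r_1\le r_k$. The objective increases by at least $z_k-1-\log z_k$, which forces $z_k=1$. Therefore $u+\alpha z_k=\alpha(1-r_*+o(1))>0$. This completes the proof of Proposition~\ref{prop:D}.\qed

\subsection{Completion of the long-run bound}

\begin{proof}[Proof of Theorem~\ref{thm:long}]
Choose $\tau>\log(1/\rho_0)$ with $e^{-\tau}>\rho_0-\delta$, and take $\alpha$ and $m$ as in Proposition~\ref{prop:D}. Both centers depend continuously on the body. Also $D(0)<0$, since $K(0)\subseteq H$. Hence $D(\tau')=0$ for some $\tau'\in(0,\tau)$.

Take $K_0=K(\tau')$ and $\rho=e^{-\tau'n/m}$. Both centers commute with affine maps, so \eqref{eq:self} can be iterated and all the resulting cuts are central. For large $m$ we have $\rho\ge\rho_0-\delta$, and \eqref{eq:classical} gives $\rho\le\rho_0$.
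\end{proof}

These runs give query lower bounds for the two methods. If $k$ divides $T$, then $K_T=\eps K_0$ with $\eps^n=\rho^T$. Since $H_{t+k}\subset\inte H_t$, the first $T-k$ centers all miss the target $K_T$.

For the centroid, the same run arises when minimizing the fixed function $f=s+\alpha\max_ix_i$. Indeed, exchanging $x_i$ and $x_k$ maps $K_0\cap\{x_i>x_k\}$ into $K_0$. So $x_k$ is a largest $x$-coordinate of the centroid, and the cut normal is a subgradient there. The value of $f$ at the $t$th centroid is $m\rho^{t/n}$, while $\min_{K_0}f=0$.

\section{Lower bounds for arbitrary algorithms}\label{sec:lower}

\subsection{The optimal constant}

Define
\[
c_*=\sup_{n,\eps}\frac{N(n,\eps)}{n\log(1/\eps)} .
\]
Corollary~\ref{cor:main} gives $c_*<2.165$. An adversary can play in one block of coordinates after another, and can restart inside its final cube. Consequently,
\[
N(n,\eps)\ge\Bigl\lfloor\frac nm\Bigr\rfloor\Bigl\lfloor\frac{\log\eps}{\log\eps_0}\Bigr\rfloor N(m,\eps_0).
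\]
So $N(n,\eps)/(n\log(1/\eps))\to c_*$. Two parts of Theorem~\ref{thm:feas} remain: the strict lower bound and the randomized statement.

\subsection{Bisection is not attainable}

\begin{lemma}[two planar cuts]\label{lem:plane}
There is $\gamma>1/4$ such that, in any planar convex body $K$, an adversary can answer two queries and retain area at least $\gamma|K|$.
\end{lemma}

\begin{proof}
Let $\beta(K)=\min_x\max_H|K\cap H|/|K|$, over closed halfplanes with $x\notin\inte H$. This quantity is continuous in $K$ and at least $1/2$. If it equals $1/2$, all lines through some point bisect $K$. Differentiating in the angle then shows that $K$ is symmetric about that point.

We claim that for every $x\in K$, some such $H$ satisfies $|K\cap H|\,\beta(K\cap H)>|K|/4$. This is clear unless all lines through $x$ bisect $K$. In that case put $x=0$, so that $K=-K$, and cut along the line through an extreme point $e$. If the half were centrally symmetric, it would contain a translate $[-e,e]+a$ of its edge, with $a\ne0$. Then $e\pm a\in K$, contradicting extremality. So $\beta(K\cap H)>1/2$, and the claim follows.

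The strict inequality survives a small shift of $H$ that excludes $x$, and small changes of $(K,x)$. The pairs $(K,x)$ with $K$ in John position and $x\in K$ form a compact set, so the margin is uniform. A small shift of the second cut finishes the proof.
\end{proof}

Fix $\rho$ with $1/2<\rho<\sqrt\gamma$. Every planar convex body contains a rectangle with a fixed fraction of its area. Hence, for some large $T$, an adversary can answer $T$ queries and pass from any rectangle to a subrectangle with at least $\rho^T$ of its area. If the old sides are $a_1\ge a_2$, both new sides are at least $\rho^Ta_2/\sqrt2$.

In $\R^n$, maintain a rectangular box and apply this strategy to its two longest sides. Continue while the second longest half-side is at least $\sqrt{2n}\,\rho^{-T}\eps$. For small $\eps$, all half-sides remain at least $\sqrt n\,\eps$, so the box always contains a translate of $\eps Q^n$. When the process stops, the volume is $O(\eps^{n-1})$, with a constant independent of $\eps$. Thus
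\[
N(n,\eps)\ge\frac{(n-1)\log(1/\eps)}{\log(1/\rho)}-O(1).
\]
Letting $\eps\to0$ and then $n\to\infty$ gives $c_*\ge1/\log(1/\rho)>1/\log2$.

\subsection{Randomization does not change the constant}

We convert a deterministic adversary into a martingale and run many copies of it. Fix $m,\eps_0$ and a small $\delta>0$, and put $T=N(m,\eps_0)\ge1$.

\textbf{Step 1: build a finite tree.}
In each position the adversary has an answer to every query in $Q^m$. By compactness, finitely many answers suffice. We obtain a finite tree of depth $T$ whose edges carry halfspaces, with two properties. The halfspaces leaving a node have no common point in $Q^m$. Each leaf has a translate of $\eps_0Q^m$ that lies in $Q^m$ and in all halfspaces on its path.

Assign to each leaf the center of its cube, and work upward. Suppose the children of a node have points $o_i$ and halfspaces $H_i$. For a probability vector $\lambda$, put $o(\lambda)=\sum_i\lambda_io_i\in Q^m$. The continuous map
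\[
\lambda\mapsto\Bigl(\frac{\dist(o(\lambda),H_i)}{\sum_j\dist(o(\lambda),H_j)}\Bigr)_i
\]
has a fixed point by Brouwer's theorem. Use it as the transition law, and assign $o(\lambda)$ to the node.

The point of each node is now the conditional mean of the leaf center. It lies outside every halfspace that can be chosen next.

\textbf{Step 2: define one stage.}
Take $J=\lfloor n/m\rfloor$ blocks of $m$ coordinates, and sample a hidden path independently in each. The target of the stage is the cube of radius $\eps_0/4$ whose center $X$ consists of the leaf centers, padded with zeros. The paths are revealed gradually. Let $o$ be the vector of current node points.

For a query $x$, call an unfinished block \emph{far} if $x$ and $o$ differ by more than $\eps_0/2$ in one of its coordinates. The oracle repeats the following until it has an answer.
\begin{itemize}
\item If the set $F$ of far blocks has at least $\delta^2J$ elements, choose for each $j\in F$ a coordinate $i_j$ and a sign $\sigma_j$ with $\sigma_j(x-o)_{i_j}>\eps_0/2$. Propose the halfspace
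\[
\Bigl\{z:\sum_{j\in F}\sigma_j(z-o)_{i_j}\le|F|\,\eps_0/2\Bigr\}.
\]
\item Otherwise, reveal the next edge in a uniformly random unfinished block. Let $H$ be its halfspace. If the block was not far, answer with $\{z:z+\frac{\eps_0}2Q^m\subseteq H\}$ in that block.
\end{itemize}
Both kinds of halfspace miss $x$, and the second kind always contains the target. The stage ends when it has answered $JT$ queries, when fewer than $\delta J$ blocks are unfinished, or when a proposal fails to contain the target. An unanswered query passes to the next stage. That stage is an independent copy, played inside the target of this one.

\textbf{Step 3: count the answers.}
Consider the idealized stage in which proposals are never checked. It agrees with the real stage until the first failure. Given its history, the blocks of $X-o$ are independent and have mean zero. A proposal can fail only if $\sum_j\sigma_j(X-o)_{i_j}>|F|\eps_0/4$. By Hoeffding's inequality, this has probability at most $\exp(-\delta^2J\eps_0^2/32)$.

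Each revealed edge fails to answer a query with conditional probability at most $\delta$. More than $(1-\delta)JT$ edges are revealed before too few blocks remain. Hence the number $S\le JT$ of answered queries satisfies, for large $J$,
\[
\E[JT-S\mid\text{earlier stages}]\le2\delta JT+(JT)^2e^{-\delta^2J\eps_0^2/32}\le3\delta JT .
\]

Run $R=\lfloor\log(1/\eps)/\log(4/\eps_0)\rfloor$ stages, and let $P$ be the last target. It does not depend on the algorithm. By Markov's inequality, at least $(1-12\delta)RJT$ queries are unsuccessful with probability at least $3/4$. Averaging over the oracle's randomness gives one fixed instance and rule with this property. Therefore
\[
\liminf\frac{N^{\rm r}(n,\eps)}{n\log(1/\eps)}\ge(1-12\delta)\frac{N(m,\eps_0)}{m\log(4/\eps_0)} .
\]
The right side approaches $c_*$ as $m\to\infty$ and $\eps_0,\delta\to0$. This completes the proof of Theorem~\ref{thm:feas}.\qed

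\subsection{Function values do not beat bisection}

The upper bound in Theorem~\ref{thm:min} is Corollary~\ref{cor:main}(ii). For the lower bound, each new affine piece must stay below all earlier function values without becoming flat. We arrange this by giving up a subspace of dimension $o(n)$.

\begin{lemma}[one phase]\label{lem:phase}
Fix $0<\eta<1/2$ and $A\ge1$. Let $n$ be large, let $n-n^{0.9}\le d\le n$, and put
\[
T=\lceil An\log n\rceil,\qquad\eps_1=\frac1n\Bigl(\frac{(1-\eta)^4}2\Bigr)^{T/n}.
\]
An adversary can answer adaptive points $y_1,\dots,y_T\in\R^d$ with vectors $g_t\in B_2^d$ so that
\begin{equation}\label{eq:order}
g_t\cdot y_s\le g_s\cdot y_s\qquad(s\le t),
\end{equation}
and so that, for some subspace $F$ of dimension at most $n^{0.8}$ and some $X\in\frac12B_2^d$,
\begin{equation}\label{eq:gap}
g_t\cdot y_t\ge\frac{\dist(y_t,F)}n,\qquad g_t\cdot X\le-2\eps_1\qquad(1\le t\le T).
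\end{equation}
\end{lemma}

\begin{proof}
Set
\[
k=\lceil n^{3/4}\rceil,\quad\zeta=n^{-0.49},\quad\mu=n^{-0.51},\quad\theta=n^{-0.3},\quad
\lambda_t=\zeta\Bigl(1+\frac{T-t}k\Bigr).
\]
For large $n$ we have $\lambda_t\le n^{-0.23}$, so $\lambda_t\theta\le\mu/4$.

We maintain a set $S$, initially $\frac12B_2^d$, and a subspace $F$, initially zero. Let $P$ be the orthogonal projection onto $F^\perp$. At time $t$, let $u=Py_t/\|Py_t\|$, or $u=0$ if $y_t\in F$. Let $P'$ project onto the orthogonal complement of $F$ and the last $k$ queries, including $y_t$. These objects are updated whenever $F$ changes.

\textbf{Step 1: apply two tests.}
First consider the points $X\in S$ with $u\cdot X>\theta\|PX\|$. If they form at least an $\eta$ fraction of $S$, keep only them and add $y_t$ to $F$. Otherwise discard them.

Next consider the points with $\|P'X\|<\|PX\|/2$. If they form at least an $\eta$ fraction, keep only them and add the last $k$ queries to $F$. Otherwise discard them.

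Either enlargement makes $u=0$, and the second makes $P=P'$. So after the tests, every $X\in S$ satisfies
\begin{equation}\label{eq:tests}
u\cdot X\le\theta\|PX\|,\qquad\|P'X\|\ge\|PX\|/2 .
\end{equation}

\textbf{Step 2: choose the cut.}
Step 3 shows that the range of $P'$ has dimension at least $n/2$. For a uniform unit vector $\xi$ in this range and any fixed $y$,
\[
\Pr\bigl(|\xi\cdot y|>\zeta\|P'y\|\bigr)\le2e^{-n^{0.02}/4},\qquad
\Pr\bigl(|\xi\cdot y|<\mu\|P'y\|\bigr)\le n^{-0.01}.
\]
So we can choose $\xi$ with $|\xi\cdot y_s|\le\zeta\|P'y_s\|$ for all $s\le t$, and with $|\xi\cdot X|\ge\mu\|P'X\|$ on a $1-\eta$ fraction of $S$. After possibly changing its sign, at least a $(1-\eta)/2$ fraction satisfies $\xi\cdot X\le-\mu\|P'X\|$. Keep that part of $S$, and answer
\[
g_t=\tfrac12(\xi+\lambda_tu).
\]

Let $P_t$ be the current projection. Then $2g_t\cdot y_t=\lambda_t\|P_ty_t\|$, which gives the first inequality in \eqref{eq:gap}. For $s<t$,
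\[
2g_t\cdot y_s\le\xi\cdot y_s+\lambda_t\|P_sy_s\|\le\lambda_s\|P_sy_s\| .
\]
Indeed, $\xi\cdot y_s=0$ if $t-s<k$, and $\lambda_s-\lambda_t\ge\zeta$ otherwise. This proves \eqref{eq:order}. Finally, \eqref{eq:tests} gives
\begin{equation}\label{eq:X}
g_t\cdot X\le-\frac\mu8\|P_tX\|\qquad(X\in S).
\end{equation}

\textbf{Step 3: bound the enlargements.}
Suppose the two tests have enlarged $F$ respectively $e_1$ and $e_2$ times. Put $v=|S|/|\frac12B_2^d|$ and $\varrho=\sup_S\|PX\|$. By construction,
\[
\dim F\le e_1+ke_2,\qquad\varrho\le(1-\theta^2)^{e_1/2}2^{-e_2},\qquad
v\ge\Bigl(\frac{(1-\eta)^3}2\Bigr)^T\eta^{e_1+e_2}.
\]
The inclusion $B_2^j\times B_2^{d-j}\subseteq\sqrt2B_2^d$ also gives
\begin{equation}\label{eq:tube}
v\le4^d\varrho^{\,d-\dim F}.
\end{equation}
Since $e_1,e_2\le T$, we have $\log(1/v)=O(n\log n)$. While $\dim F\le n/4$, inequality \eqref{eq:tube} gives $\log(1/\varrho)=O(\log n)$. Then $e_1=O(n^{0.6}\log n)$ and $e_2=O(\log n)$, so $\dim F\le n^{0.8}$. One query adds at most $k$ dimensions, so these bounds hold throughout by induction.

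At the end, $e_1+e_2=o(T)$ and $d-\dim F=(1-o(1))n$. Hence \eqref{eq:tube} yields $\varrho\ge n\eps_1$ for large $n$. Choose $X\in S$ with $\|PX\|\ge\varrho/2$. By \eqref{eq:X}, $g_t\cdot X\le-\mu\varrho/16\le-2\eps_1$ for all $t$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:min}]
We build $f$ as a maximum of convex functions, one phase at a time. The subspace given up in one phase waits during the next phase and then returns.

\textbf{The invariant.}
Between phases we have numbers $a\in\R$ and $b>0$, and affine coordinates $(y,z)\in\R^d\times\R^{n-d}$ with $n-d\le n^{0.9}$. They satisfy two conditions.
\begin{enumerate}
\item[(a)] The function $U=a+b\max\{\|y\|,\eps_1\|z\|\}$ is $1$-Lipschitz in the original coordinates. At each past query it is at most the reported value.
\item[(b)] The set $\{\|y\|\le1,\ \|z\|\le1\}$ lies in $B_2^n$, and $f\le a-b$ on it.
\end{enumerate}
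Initially $y$ is the original coordinate vector, $a=0$, $b=1$ and $f=-1$.

\textbf{One phase.}
First include in the maximum the functions $a+b\eps_1(\|y\|-2)$ and $a+b\eps_1(\|z\|-2)$. At each of the next $T$ queries, apply Lemma~\ref{lem:phase} to the $y$-coordinate and include $a+b\,g_t\cdot y$. Report the value and a subgradient of the current maximum.

All new functions are convex and at most $U$, hence $1$-Lipschitz. By (a) and \eqref{eq:order}, they change no reported value. So all reported subgradients remain valid.

\textbf{Restoring the invariant.}
Let $R$ be the orthogonal projection onto $(F+\R X)^\perp$ in $\R^d$, and set
\[
y'=\Bigl(\frac{2Ry}{\eps_1},\,z\Bigr),\qquad z'=\frac{2(I-R)(y-X)}{\eps_1},\qquad
a'=a-\frac{b\eps_1}2,\qquad b'=\frac{b\eps_1}{12n}.
\]
The space of $z'$ has dimension at most $n^{0.8}+1$. If $\|y'\|,\|z'\|\le1$, then $\|y-X\|\le\eps_1$ and $\|z\|\le1$. There \eqref{eq:gap} gives $f\le a-b\eps_1\le a'-b'$, which proves (b).

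For (a), put
\[
h=\max\{\|Ry\|/n,\ \eps_1(\|y\|-2),\ \eps_1(\|z\|-2)\}\ge0 .
\]
By \eqref{eq:gap}, every value reported in this phase is at least $a+bh$. Also $a+bh\le U$. From the definition of $h$,
\[
\max\{\|y'\|,\eps_1\|z'\|\}\le5+3nh/\eps_1 .
\]
Hence the new function $U'$ satisfies $U'\le a+bh\le U$. This proves (a).

\textbf{The count.}
After $j$ phases, $b=(\eps_1/12n)^j$. All $jT$ reported values are at least $a$, while $\min_{B_2^n}f\le a-b$. Counting the output as a query, we get $N^{\min}(n,\eps)\ge jT$ whenever $\eps<b$. For large $n$,
\[
\log\frac{12n}{\eps_1}\le\frac Tn\Bigl(\log\frac2{(1-\eta)^4}+\frac3A\Bigr).
\]
Choose $\eta$ small, then $A$ large, and then $C$ so large that rounding $j$ is negligible for $\eps\le n^{-C}$. This gives the theorem.
\end{proof}

\section{Conclusion}

In high dimension, the one-step constants of Gr\"unbaum and Khachiyan are the true worst-case rates of their methods. Neither is the best possible rate: cuts through an $L^p$-Santal\'o point make strictly faster progress. For feasibility, the best leading constant exists, is unaffected by randomization, and lies strictly between those of bisection and the center of gravity.

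The value of $c_*$ remains open, and the factor $0.63$ has not been optimized. We also do not know whether function values make minimization strictly easier than feasibility, or which constant a deterministic polynomial-time method can reach.

\begin{thebibliography}{99}\small
\bibitem{BO} A. Basu and T. Oertel. Centerpoints: a link between optimization and convex geometry. \emph{SIAM J. Optim.} 27 (2017), 866--889.
\bibitem{BMR} B. Berndtsson, V. Mastrantonis and Y. A. Rubinstein. $L^p$-polarity, Mahler volumes, and the isotropic constant. arXiv:2304.14363.
\bibitem{BV} D. Bertsimas and S. Vempala. Solving convex programs by random walks. \emph{J. ACM} 51 (2004), 540--556.
\bibitem{BGP} G. Braun, C. Guzm\'an and S. Pokutta. Lower bounds on the oracle complexity of nonsmooth convex optimization via information theory. \emph{IEEE Trans. Inform. Theory} 63 (2017).
\bibitem{BE} S. Bubeck and R. Eldan. The entropic barrier: a simple and optimal universal self-concordant barrier. arXiv:1412.1587.
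\bibitem{BJ} S. Bubeck, Q. Jiang, Y. T. Lee, Y. Li and A. Sidford. Complexity of highly parallel non-smooth convex optimization. \emph{NeurIPS}, 2019.
\bibitem{Gr} B. Gr\"unbaum. Partitions of mass-distributions and of convex bodies by hyperplanes. \emph{Pacific J. Math.} 10 (1960), 1257--1261.
\bibitem{KPB} S. Karlin, F. Proschan and R. E. Barlow. Moment inequalities of P\'olya frequency functions. \emph{Pacific J. Math.} 11 (1961), 1023--1033.
\bibitem{Kh} L. G. Khachiyan. An inequality for the volume of inscribed ellipsoids. \emph{Discrete Comput. Geom.} 5 (1990), 219--222.
\bibitem{Le} A. Yu. Levin. On an algorithm for the minimization of convex functions. \emph{Soviet Math. Dokl.} 6 (1965).
\bibitem{NY} A. S. Nemirovski and D. B. Yudin. \emph{Problem Complexity and Method Efficiency in Optimization}. Wiley, 1983.
\bibitem{Ne} D. J. Newman. Location of the maximum on unimodal surfaces. \emph{J. ACM} 12 (1965), 395--398.
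\bibitem{TKE} S. P. Tarasov, L. G. Khachiyan and I. I. Erlikh. The method of inscribed ellipsoids. \emph{Soviet Math. Dokl.} 37 (1988), 226--230.
\bibitem{Va} P. M. Vaidya. A new algorithm for minimizing convex functions over convex sets. \emph{Math. Program.} 73 (1996), 291--341.
\bibitem{Zh} Zhou Longfei. Sharp volume contraction of a centrally cut John ellipsoid. arXiv:2611.29323.
\bibitem{ZZL} Zhou Longfei, Haijun Zou and Tianhao Liu. A spectral proof of Khachiyan's ellipsoid conjecture. arXiv:2609.28447.
\end{thebibliography}
\end{document}
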